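\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\def\xR{\mathbf{R}}
\def\eps{\varepsilon}
\def\J{\mathcal{J}}
\def\mez{\tfrac12}
\def\se{\sqrt e\,}
\def\L#1{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Global smoothing for water waves with surface tension]{Global smoothing and decay in the energy space for water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional water waves with surface tension over arbitrarily long times, using no a priori bound other than the conserved energy. Our main result is a monotonicity formula which holds however steep the free surface becomes. It implies that, for small energy and for any depth, the $1/4$-smoothing effect holds globally in time at the energy level, along every curve slower than the minimal group velocity. It also implies that every global solution of small energy decays in the corresponding cone. For pure capillary waves on deep water we obtain local energy decay for solutions of any size.
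\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A perfect fluid in irrotational motion occupies the plane domain
$$
\Omega_t=\{(x,y)\in\xR^2 : -h<y<\eta(t,x)\},\qquad 0<h\le\infty .
$$
Let $\phi$ be the velocity potential and $\psi$ its trace on the free surface. Let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$ be the Dirichlet--Neumann operator. With unit surface tension, the motion is governed by
\begin{equation}\label{WW}
\left\{\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi+g\eta-\partial_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)
+\frac12\psi_x^2-\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}=0 .
\end{aligned}\right.
\end{equation}
By scaling, we may take $g=1$ (gravity-capillary waves) or $g=0$ (pure capillary waves). A \emph{solution} on $[0,T]$ will mean a solution in $C^0([0,T];H^{s+\frac12}(\xR)\times H^s(\xR))$, for some $s>5/2$, with $\inf\eta>-h$. This regularity only serves to justify computations. The energy $E=\int e\,dx$ is conserved, where
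$$
e(t,x)=\frac12\int_{-h}^{\eta(t,x)}|\nabla\phi|^2\,dy+\frac g2\,\eta^2+\sqrt{1+\eta_x^2}-1 .
$$

Alazard, Burq and Zuily \cite{ABZ} solved the Cauchy problem locally in time in this class. They also proved that solutions gain $1/4$ of a derivative locally in space, a smoothing effect first found by Christianson, Hur and Staffilani \cite{CHS}. The regularity threshold has since been lowered \cite{Ng,Ai,Wan}. These estimates are local in time, and their constants depend on norms which the energy does not control.

Much less is known for large times. Small localized data give global solutions for pure capillary waves on deep water \cite{IT1,IP}, and for three-dimensional gravity-capillary waves \cite{DIPP}. To our knowledge the question is open for \eqref{WW} with $g=1$. The basic obstacle is that the energy is supercritical: a wave of arbitrarily small energy may be arbitrarily steep, and may even splash \cite{CCFGG}. The global in time Morawetz inequalities of Alazard, Ifrim and Tataru \cite{AIT1,AIT2} avoid this obstacle by assuming that the solution stays small, for all times, in norms at or above the scaling. We show that, with surface tension, such an assumption is not needed.

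Introduce the dispersion relation and the minimal group velocity,
$$
\omega(\xi)=\sqrt{(g+\xi^2)\,|\xi|\tanh(h|\xi|)},\qquad c_*=\inf_{\xi>0}\omega'(\xi).
$$
If $g=1$ then $c_*>0$. On deep water $c_*\approx1.086$, which is about $18$ cm/s for water. Our first result is the global smoothing effect.

\begin{theo}\label{T1}
Let $g=1$, $0<h\le\infty$ and $0\le c_0<c_*$. There are $\eps,C>0$, depending only on $h$ and $c_0$, with the following property. For every $T>0$, every solution on $[0,T]$ with $E\le\eps$, and every Lipschitz function $X(t)$ with $|X'|\le c_0$,
\begin{equation}\label{LED}
\int_0^T\!\!\int_{|x-X(t)|\le1}e\,dx\,dt\le C\min\Big\{E,\ \max_{t\in\{0,T\}}\|\eta(t)\|_{H^{3/4}}\|\psi(t)\|_{H^{1/4}}\Big\}.
\end{equation}
\end{theo}

\begin{rema}
(i) The left side measures $(\eta,\psi)$ at the level $H^1\times H^{1/2}$, so the second bound is a gain of $1/4$ of a derivative. Summing over translates, one can replace the window by the weight $\L{x-X(t)}^{-1-\gamma}$, $\gamma>0$. This is the square of the weight used in \cite{ABZ}.

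(ii) The proof only uses that $\int_x^{x+1}e\le\eps$ for all $t$ and $x$. Thus Theorems~\ref{T1} and \ref{T2} apply to solutions of any energy, unless a fixed amount of energy concentrates on a unit interval.

(iii) The threshold $c_*$ is forced by the linearized system. A linear wave packet of width $n$ and group velocity $c_*$ follows the line $x=c_*t$ for a time at least of order $n^2$. It contributes at least of order $nE$ to the left side of \eqref{LED}.
\end{rema}

For linear waves, the region $|x|<c_*t$ is eventually calm \cite{Wh}. Our second result extends this to the nonlinear problem, with no localization of the data and no bound on the growth of Sobolev norms.

\begin{theo}\label{T2}
Let $g=1$, $0<h\le\infty$ and $0\le c_0<c_*$. There are $\eps,C>0$ such that every solution on $[0,\infty)$ with $E\le\eps$ satisfies
\begin{gather}
\int_1^\infty\Big(\int_{|x|\le c_0t}e\,dx\Big)\frac{dt}{t}\le CE,\label{cone1}\\
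\lim_{t\to\infty}\ \sup_{|x|\le c_0t}\Big(\int_t^{t+1}\!\!\int_{x-1}^{x+1}e\,dx'dt'+\int_{x-1}^{x+1}\eta(t,x')^2\,dx'\Big)=0.\label{cone2}
\end{gather}
\end{theo}

Without gravity there is no smallness assumption at all. A capillary wave on deep water either leaves the class of smooth graphs in finite time, or disperses locally.

\begin{theo}\label{T3}
Let $g=0$ and $h=\infty$. There is an absolute constant $C$ such that, for every solution on $[0,T]$, every $x_0\in\xR$ and every $L\ge C(\|\eta(0)\|_{L^\infty}+E+E^{1/2}T^{1/3})$,
\begin{equation}\label{cap}
\int_0^T\!\!\int_{|x-x_0|\le L}e\,dx\,dt\le CL\Big(E^{1/2}\|\eta(0)\|_{\dot H^{1/2}}+E\,T^{1/3}\Big).
\end{equation}
In particular, if the solution is global and $L(T)=o(T^{2/3})$, then
$$
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_{|x|\le L(T)}e\,dx\,dt=0.
$$
\end{theo}

These theorems exclude breathers, that is, nonzero solutions such that $e(t+P,x+cP)=e(t,x)$ for some period $P>0$. If $g=1$, there are none with $|c|\le c_0$ and $E\le\eps$. If $g=0$ and $h=\infty$, there are none with $c=0$, whatever their energy. Solitary waves were excluded in the latter case by Ifrim and Tataru \cite{IT2}.

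The closest earlier result is \cite[Theorem 1.1]{AIT2}, and we go beyond it in three ways. First, it assumes uniform in time smallness of a scale invariant norm and of the $H^2$ norm of $\eta$. This forces the slope to be small, and is not known to be propagated. Our assumption bears on the initial data only, and allows any slope. Second, it requires a low Bond number, whereas we allow any depth, and also treat $g=0$. Third, it concerns fixed windows, whereas we reach every speed below $c_*$, which is what gives Theorem~\ref{T2}. On the other hand, the constants in \cite{AIT2} are uniform in the depth and as the surface tension vanishes, and we make no such claim.

We stress that we do not prove global existence. Theorems~\ref{T1} and \ref{T3} hold on the whole lifespan of the solution, while Theorem~\ref{T2} concerns those solutions which are global. Also, unlike the local theory of \cite{ABZ}, our results require a flat or infinitely deep bottom, and the smoothing is proved at the energy level only.

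The key technical result is the following monotonicity formula.

\begin{theo}\label{T4}
Assume either that $g=1$, $0<h\le\infty$, $0\le c_0<c_*$, or that $g=0$, $h=\infty$, $c_0=0$. There are $\delta,C>0$ and a continuous bilinear form $\mathcal B$ on $H^{3/4}\times H^{1/4}$ with the following property. Given a solution, set $\J(t,x)=\mathcal B(\eta(t,x+\cdot),\psi(t,x+\cdot))$. At every time $t$ such that
\begin{equation}\label{Hd}
\|\eta(t)\|_{L^\infty}\le\delta/2,\qquad \sup_x\int_x^{x+1}e(t,x')\,dx'\le\delta^2,
\end{equation}
we have, for all $x$,
\begin{gather}
\partial_t\J\ge c_0|\partial_x\J|+\int_{x-1}^{x+1}e(t,x')\,dx',\label{mono}\\
|\J|\le C\Big(E+E^{1/2}\|1_{|D|\le2}\,\eta(t)\|_{\dot H^{1/2}}\Big).\label{Jb}
\end{gather}
\end{theo}

In \S\ref{s2} we collect exact identities for the Dirichlet--Neumann operator. In \S\ref{s3} we introduce a symbolic calculus whose remainders are controlled by the energy density alone. It takes the place of the paradifferential calculus of \cite{ABZ}, which is not available here. We prove in \S\ref{s4} that a corrected momentum flux is coercive. Theorem~\ref{T4} follows in \S\ref{s5}, and the other theorems in \S\ref{s6}.

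Let us explain the mechanism. The function $\J$ is essentially the momentum to the right of $x$. Its flux is the radiation stress of Longuet-Higgins and Stewart \cite{LHS}, which for a linear wave equals $\xi\omega'/\omega$ times the energy density. To make the flux coercive, we add the time derivative of a virial term $(\beta(D)\eta)\psi$, where $\beta$ is dictated by the equipartition of energy of linear waves. For short waves $\beta=3/4$. The main observation is that, for this value, the \emph{nonlinear} flux is
$$
\int\Big(\frac{11}8\phi_x^2+\frac18\phi_y^2\Big)dy+1-\frac1{\sqrt{1+\eta_x^2}}+\frac14\frac{\eta_x^2}{\sqrt{1+\eta_x^2}},
$$
which controls the kinetic and surface energies at every slope. Steep parts of the surface are confined to a thin layer, where this positivity applies. Below the layer, linear theory applies.

Several ingredients come from earlier work. The local momentum law is classical; see \cite{BO} and \cite{AIT1,AIT2}. The virial $\int\eta\psi$ was studied by Alazard and Zuily \cite{AZ}, and related multipliers by Alazard \cite{Al}. Our low frequency corrector is a linearized form of the third momentum density of \cite{AIT1}, where errors are also absorbed by using translates. The passage from monotonicity to decay follows ideas of Martel and Merle \cite{MM} and of \cite{KMM,KMPP}.

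\section{The Dirichlet--Neumann operator}\label{s2}

\subsection{Notation}
The potential $\phi$ is the harmonic extension of $\psi$ with $\nabla\phi\in L^2(\Omega_t)$, and with $\phi_y=0$ on the bottom if $h<\infty$. It is $C^2$ up to the free surface, and $(\eta,\psi)\in C^1([0,T];H^{s-1}\times H^{s-\frac32})$; see \cite{ABZ,La}. We write $U=(u,v)=\nabla\phi$, denote by $(V,B)$ its trace on the free surface, and set
$$
p=\eta_x,\qquad \L p=\sqrt{1+p^2},\qquad \sigma=\frac p{\L p},\qquad \ell=\L p-1,\qquad \Lambda=\ell-\mez\sigma^2.
$$
Then $\psi_x=V+Bp$, and \eqref{WW} reads
\begin{equation}\label{WW2}
\eta_t=B-Vp,\qquad \psi_t=-g\eta+\sigma_x-N,\qquad N=\mez(V^2-B^2)+VBp.
\end{equation}
One has $\Lambda=\ell^2(2\L p+1)/(2\L p^2)$ and $p\sigma-\sigma^2=\ell^2(\L p+1)/\L p^2$. Hence, for all $p\in\xR$,
\begin{equation}\label{elem}
0\le\Lambda\le p\sigma-\sigma^2,\qquad \mez\sigma^2\le1-\frac1{\L p},\qquad |p-\sigma|\le\ell\le e,\qquad \sigma^2\le2e.
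\end{equation}

Let $0<\delta\le\min(1,h)/2$ and assume $|\eta|\le\delta/2$. The line $y=-\delta$ divides the fluid into an upper layer and a lower region of depth $d=h-\delta$. We write
$$
\int_+=\int_{-\delta}^{\eta}dy,\qquad \int_-=\int_{-h}^{-\delta}dy,
$$
and
$$
f=\phi|_{y=-\delta},\qquad r=\psi-f=\int_+v,\qquad \tilde r=\int_+u,\qquad q=\int_{-h}^\eta uv\,dy .
$$
In the lower region, $\phi$ is the usual harmonic extension of $f\in L^2$. So $v|_{y=-\delta}=G_0f$, where $G_0=|D|\tanh(d|D|)$. We put $u_b=u|_{y=-h}$ if $h<\infty$, and $u_b=0$ otherwise.

\subsection{Exact identities}
\begin{lemm}\label{Lid}
There holds
\begin{gather}
\eta_t=G_0f-\partial_x\tilde r,\qquad N=\partial_xq+\mez u_b^2,\label{id1}\\
(\eta+\delta)N=\frac12\int_+(u^2-v^2)+\partial_x\int_+(y+\delta)uv.\label{id2}
\end{gather}
Moreover $m=\eta\psi_x$ satisfies $\partial_tm+\partial_xS=0$, where
\begin{equation}\label{S}
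S=\frac12\int_{-h}^\eta(u^2-v^2)\,dy+1-\frac1{\L p}-\frac g2\eta^2-\eta\psi_t .
\end{equation}
\end{lemm}

\begin{proof}
The Cauchy--Riemann equations $u_x=-v_y$, $v_x=u_y$ imply
\begin{equation}\label{CR}
\partial_x(uv)=\mez\partial_y(u^2-v^2),\qquad \mez\partial_x(u^2-v^2)=-\partial_y(uv).
\end{equation}
Differentiating $\tilde r$, $q$ and $\int_+(y+\delta)uv$ in $x$ then gives \eqref{id1} and \eqref{id2}. In the same way,
$$
\frac12\partial_x\int_{-h}^\eta(u^2-v^2)\,dy=\mez p(V^2-B^2)-VB=-(\psi_x\eta_t+pN).
$$
Finally $\partial_tm=\psi_x\eta_t-p\psi_t+\partial_x(\eta\psi_t)$, and $-p\psi_t=pN+\partial_x(\frac g2\eta^2+\L p^{-1})$.
\end{proof}

\section{Linearization in the energy space}\label{s3}

In this section and the next we work at a fixed time at which \eqref{Hd} holds. There are two small parameters, $\delta$ and a frequency $\kappa\in(0,1]$. We will choose $\kappa$ first.

Fix smooth even functions $\chi_j(\xi)=\bar\chi_j(\xi/\kappa)$, $j=0,1$, such that $\chi_0^2+\chi_1^2=1$, $\chi_0=1$ for $|\xi|\le\kappa$, and $\chi_0=0$ for $|\xi|\ge2\kappa$. Set $\zeta(\xi)=\chi_0(4\xi)$ and $\tilde\chi(\xi)=\chi_0(\xi/3)$. Fourier multipliers act in $x$ and are denoted by their symbols. For a function $k$ on $\xR$, or on the lower region, we write $k_j=\chi_jk$.

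\subsection{Symbolic calculus}
\begin{defi}
We write $F=O(e)$ if $|F|\le\mu*e$, where $\mu$ is a finite positive measure which does not depend on the solution, and whose mass stays bounded as $\delta\to0$ with $\kappa$ fixed. We write $F=o(e)$ if this mass tends to $0$ with $\delta$.

We write $k=O(\se)$ if $k^2=O(e)$, or, for a function on the lower region, if $\int_-k^2=O(e)$. The notation $o(\se)$ is defined likewise.

We write $F\equiv F'$ if $F-F'=o(e)+\partial_xO(e)+F''$, where $F''\in L^1$ has its spectrum in $\{|\xi|\ge\kappa/2\}$. We write $F\succeq F'$ if $F\equiv F'+P$ with $P\ge0$.
\end{defi}

By Young's inequality, $O(\se)O(\se)=O(e)$ and $O(\se)o(\se)=o(e)$. When we discard a term $F''$ as above, we say that we do so \emph{by spectral separation}. This applies to the product of two $L^2$ functions whose spectra lie in $\{|\xi|\le b\}$ and $\{|\xi|\ge b+\kappa/2\}$.

Let $S^{-n}$ be the class of smooth symbols with $|\partial^ja|\le C_j\L\xi^{-n-j}$ for all $j$. A symbol $a$ is \emph{admissible} if $a(-\xi)=\overline{a(\xi)}$ and $a$ is the sum of a constant and an element of $S^{-1}$, with bounds uniform in $\delta$. Its kernel is then a finite measure with finite first moment. If $a$ acts on functions with spectrum in $\{|\xi|\ge\kappa\}$, it may be multiplied by $1-\zeta$. In that case we only require these properties for $|\xi|\ge\kappa/4$.

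\begin{lemm}\label{Lcalc}
Let $a$ be admissible and $k,k'=O(\se)$.
\begin{enumerate}
\item[(i)] The operator $a$ preserves the classes $O(\se)$ and $o(\se)$.
\item[(ii)] $(ak)k'\equiv k\,(\bar ak')$. In particular $k^2\equiv k_0^2+k_1^2$.
\item[(iii)] If $a$ is real and $\inf_{|\xi|\ge\kappa/4}a>0$, then $(ak_1)k_1\succeq0$.
\item[(iv)] If $|F|\le Ce$ and $|K(x)|\le C\L x^{-2}$, then $K*F=o(\se)$.
\end{enumerate}
For functions on the lower region, {\rm(ii)} and {\rm(iii)} hold after applying $\int_-$.
\end{lemm}

\begin{proof}
The first point is Jensen's inequality. For (ii), integrate the identity
$$
k(x)k'(x+z)-k(x-z)k'(x)=\partial_x\int_0^zk(x+z'-z)k'(x+z')\,dz'
$$
against the kernel of $a$. Since this kernel has a finite first moment, the result is $\partial_xO(e)$. For (iii), apply (ii) to $\sqrt a$. For (iv), \eqref{Hd} gives $|K*F|\le C\delta^2$, so $(K*F)^2\le C\delta^2|K|*e$.
\end{proof}

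We set
$$
\eta^\sharp=(1-\zeta)\eta,\qquad f^\sharp=(1-\zeta)f,\qquad \psi^\sharp=\psi-\zeta f=f^\sharp+r .
$$
We also set $F^\sharp=(1-\zeta)\phi$ in the lower region, and $\phi^\sharp=\phi-\zeta f$ in the upper layer. The traces of $\phi^\sharp$ on the two sides of that layer are $f^\sharp$ and $\psi^\sharp$.

\begin{lemm}\label{Lsize}
Let $a\in S^{-2}$ be admissible.
\begin{enumerate}
\item[(i)] $\sigma$, $g\eta$, and $U$ on the lower region, are $O(\se)$. Moreover $|q|\le e$.
\item[(ii)] $r$, $\tilde r$, $u_b^2$, $\tilde\chi N$ and $\sup_{-\delta\le y\le\eta}|\phi-f|$ are $o(\se)$, and $u_b=O(\se)$.
\item[(iii)] $ap=a\sigma+o(\se)$ and $\eta^\sharp=\partial_x^{-1}(1-\zeta)\sigma+o(\se)=O(\se)$.
\item[(iv)] $F^\sharp$, $f^\sharp$, $\psi^\sharp$, $af_x$, $aG_0f$, $\tilde\chi\psi_x$ and $\tilde\chi\psi_t$ are $O(\se)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The first point follows from \eqref{elem} and the definition of $e$. The upper layer has thickness at most $3\delta/2$, so $r^2$, $\tilde r^2$ and $(\phi-f)^2$ are at most $3\delta e$. If $h<\infty$, even reflection across the bottom and the mean value property give $u_b^2\le C\int_{|x'-x|\le h/2}e\le C\delta^2$. For $\tilde\chi N$, use \eqref{id1} and Lemma~\ref{Lcalc}(iv).

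The kernels of $a$ and of $\partial_x^{-1}(1-\zeta)$ are bounded and rapidly decreasing. So (iii) follows from Lemma~\ref{Lcalc}(iv) applied to $p-\sigma$.

For (iv), note that $F^\sharp=\partial_x^{-1}(1-\zeta)u$. Apply the inequality $k(x,-\delta)^2\le C\int_-(k^2+k_y^2)$ to $k=F^\sharp$, $au$ and $av$. Their $y$-derivatives are $(1-\zeta)v$, $a\partial_xv$ and $-a\partial_xu$, which are all $O(\se)$. The remaining assertions follow from $\psi=f+r$ and \eqref{WW2}.
\end{proof}

\subsection{Quadratic forms in the velocity}
\begin{lemm}\label{LGreen}
If $b$ is admissible and real, and $a$ is admissible, then
\begin{gather}
(b\chi_1^2G_0f)\,f^\sharp\equiv\int_-(bU_1)\cdot U_1,\qquad
(af_1)^2\equiv\int_-\Big(\frac{|a|^2}{G_0}U_1\Big)\cdot U_1,\label{Gr}\\
\frac12\int_-(u_1^2-v_1^2)\equiv\int_-(\tau U_1)\cdot U_1,\label{aniso}
\end{gather}
where $\tau(\xi)=d\xi/\sinh(2d\xi)$ if $h<\infty$, and $\tau=0$ if $h=\infty$.
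\end{lemm}

\begin{proof}
Let $b'=b\chi_1^2$. Since $v_y=-u_x$, and $v$ vanishes at the bottom or at infinite depth,
$$
(b'G_0f)f^\sharp=\int_-\partial_y\big((b'v)F^\sharp\big)=\int_-(b'U)\cdot\nabla F^\sharp-\partial_x\int_-(b'u)F^\sharp .
$$
The last integral is $O(e)$, and $\nabla F^\sharp=(1-\zeta)U$. The first formula now follows from Lemma~\ref{Lcalc}(ii). The second is the case $b=|a|^2/G_0$, because $(af_1)^2\equiv(|a|^2\chi_1^2f^\sharp)f^\sharp$.

If $h=\infty$, the spectrum of $u_1-iv_1$ lies in one of the two half-lines forming $\{|\xi|\ge\kappa\}$. So the spectrum of $u_1^2-v_1^2=\operatorname{Re}(u_1-iv_1)^2$ lies in $\{|\xi|\ge2\kappa\}$, which gives \eqref{aniso}. If $h<\infty$, then \eqref{CR}, applied to $U_1$, gives
$$
\frac12\int_-(u_1^2-v_1^2)=\frac d2(\chi_1u_b)^2-\partial_x\int_-(y+\delta)u_1v_1 .
$$
Since $\chi_1u_b=\cosh(dD)^{-1}\partial_xf_1$, we conclude by \eqref{Gr}.
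\end{proof}

\subsection{Linearization of the momentum}
\begin{lemm}\label{Lsplit}
For $Z=\psi_t$ and for $Z=\psi_x$, we have $\eta Z\equiv\eta_0Z_0+(\chi_1^2\eta)Z$.
\end{lemm}

\begin{proof}
We must show that $(\chi_0^2\eta)Z\equiv(\chi_0\eta)(\chi_0Z)$. Write $\eta=\zeta\eta+\eta^\sharp$. The contribution of $\zeta\eta$ to the difference is $(\zeta\eta)(1-\chi_0)Z$, which is discarded by spectral separation. For $\eta^\sharp$, spectral separation allows us to replace $Z$ by $\tilde\chi Z$. Both factors are then $O(\se)$, and Lemma~\ref{Lcalc}(ii) applies.
\end{proof}

The next result is the most delicate one in this section. The slope $p$ is not controlled in $L^2$, and $\psi$ is not controlled in $L^\infty$. We move the momentum density onto a Lipschitz curve lying just below the free surface.

\begin{prop}\label{Pmom}
We have $m\equiv\eta_0\partial_x\psi_0-\sigma_1f_1$.
\end{prop}

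\begin{proof}
\textbf{a)} We claim that $p\psi^\sharp\equiv\sigma f^\sharp$. Let $K(x)=\exp(-|x|/\delta)$ and
$$
z=(1_{x>0}K)*(p-\sigma)+K*|p-\sigma| .
$$
By \eqref{elem} and \eqref{Hd},
$$
0\le z\le2K*e\le C\delta^2,\qquad |z_x-(p-\sigma)|\le2\delta^{-1}K*e\le C\delta .
$$
As $\|K\|_{L^1}=2\delta$, this shows that $z^{1/2}=o(\se)$ and $z_x=p-\sigma+o(\se)$. For small $\delta$, the curve $y=\underline\eta:=\eta-z$ lies in the upper layer, and $\underline\eta_x=\sigma+o(\se)$. Now
$$
\partial_x\int_{\underline\eta}^\eta\phi^\sharp dy=p\psi^\sharp-\underline\eta_x\,\phi^\sharp(x,\underline\eta)+\int_{\underline\eta}^\eta(u-\zeta f_x)\,dy .
$$
By Lemma~\ref{Lsize}, $\phi^\sharp=f^\sharp+o(\se)$ uniformly in $y$. Hence the integral on the left is $O(e)$, and $\underline\eta_x\phi^\sharp(x,\underline\eta)=\sigma f^\sharp+o(e)$. The last integral is at most $(2ze)^{1/2}+z|\zeta f_x|=o(e)$. This proves the claim.

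\textbf{b)} By spectral separation, $(\chi_1^2\eta)\psi_x\equiv(\chi_1^2\eta)\partial_x\psi^\sharp$. Since $(\chi_1^2\eta)\psi^\sharp=O(e)$, this is equivalent to
$$
-(\chi_1^2p)\psi^\sharp=-p\psi^\sharp+(\chi_0^2p)\psi^\sharp\equiv-\sigma f^\sharp+(\chi_0^2\sigma)f^\sharp\equiv-\sigma_1f_1 .
$$
We conclude with Lemma~\ref{Lsplit}.
\end{proof}

\section{Equipartition}\label{s4}

Let $\omega_d$ be the dispersion relation for the depth $d$. Fix $\lambda\in(0,1)$, with $c_0<\lambda c_*$ if $g=1$, and set $\alpha=(1-\lambda)/4$. Introduce the symbols
\begin{equation}\label{theta}
\theta(\xi)=\frac{\xi\omega_d'}{2\omega_d}=\frac{g+3\xi^2}{4(g+\xi^2)}+\frac\tau2\ \ge\frac14,\qquad \beta=\theta-\tau .
\end{equation}
Note that $\beta-\frac34\in S^{-2}$. The ratio $\omega_d'/\omega'$ tends to $1$ uniformly as $\delta\to0$. So we may assume that
\begin{equation}\label{slow}
c_0\le\lambda\,\omega_d'(\xi)\qquad\text{for all }\xi>0 .
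\end{equation}
Below, $c$ is any number with $|c|\le c_0$, and all the measures are independent of $c$.

By Lemma~\ref{Lcalc}(ii), $e\equiv e_{\rm low}+e_{\rm high}$, where
\begin{align*}
e_{\rm low}&=\frac12\Big(\int_-|U_0|^2+\sigma_0^2+g\eta_0^2\Big),\\
e_{\rm high}&=\frac12\Big(\int_-|U_1|^2+\sigma_1^2+g\eta_1^2\Big)+\frac12\int_+|U|^2+\Lambda .
\end{align*}
Similarly, \eqref{S}, \eqref{elem} and Lemma~\ref{Lsplit} give $S\succeq S_{\rm low}+S_{\rm high}$, where
\begin{align*}
S_{\rm low}&=\frac12\int_-(u_0^2-v_0^2)+\frac12\sigma_0^2-\frac g2\eta_0^2-\eta_0\partial_t\psi_0,\\
S_{\rm high}&=\frac12\int_+(u^2-v^2)+\frac12\int_-(u_1^2-v_1^2)+\frac12\sigma_1^2-\frac g2\eta_1^2-(\chi_1^2\eta)\psi_t .
\end{align*}

\subsection{High frequencies}
\begin{prop}\label{Phigh}
Let $B_{\rm high}=(\beta\chi_1^2\eta)\,(1-\zeta)\psi$. Then $B_{\rm high}=O(e)$, and
$$
S_{\rm high}+\partial_tB_{\rm high}+c\,\sigma_1f_1\succeq\alpha\,e_{\rm high}.
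$$
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{Lsize}. Write $\chi_1^2\eta=\eta_K+\eta_P$, with $\eta_K=\beta\chi_1^2\eta$ and $\eta_P=(1-\beta)\chi_1^2\eta$. The first part will produce kinetic energy, and the second potential energy.

\textbf{a)} We claim that
\begin{equation}\label{Kpart}
-\eta_K\psi_t+\partial_tB_{\rm high}\equiv\frac34\int_+|U|^2+\int_-(\beta U_1)\cdot U_1 .
\end{equation}
By spectral separation, the left side is equivalent to $(\beta\chi_1^2\eta_t)\psi^\sharp$. Write $\beta\chi_1^2=\frac34+a$, with $a\in S^{-2}$. By \eqref{id1} and Lemma~\ref{Lsize}, we have $a\eta_t=aG_0f+o(\se)$, so $(a\eta_t)\psi^\sharp\equiv(aG_0f)f^\sharp$.

Next, integrating $\operatorname{div}(\phi^\sharp\nabla\phi)=|U|^2-u\,\zeta f_x$ across the upper layer gives
$$
\eta_t\psi^\sharp=\int_+|U|^2-\tilde r\,\zeta f_x+(G_0f)f^\sharp-\partial_x\int_+\phi^\sharp u\ \equiv\int_+|U|^2+(G_0f)f^\sharp .
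$$
Adding the two contributions and using \eqref{Gr}, we obtain \eqref{Kpart}.

\textbf{b)} We claim that
\begin{equation}\label{Ppart}
\begin{aligned}
-\eta_P\psi_t\equiv{}&g\big((1-\beta)\eta_1\big)\eta_1+\big((1-\beta)\sigma_1\big)\sigma_1\\
&+\frac14(p\sigma-\sigma^2)+\frac18\int_+(u^2-v^2).
\end{aligned}
\end{equation}
By \eqref{WW2}, the left side is $g\eta_P\eta-\eta_P\sigma_x+\eta_PN$. The term $g\eta_P\eta$ is equivalent to the first term on the right. Now write $(1-\beta)\chi_1^2=\frac14+a$, with $a\in S^{-2}$. Since $\eta_P\sigma=O(e)$, Lemma~\ref{Lsize}(iii) gives
$$
-\eta_P\sigma_x\equiv\tfrac14p\sigma+(ap)\sigma\equiv\tfrac14p\sigma+(a\sigma)\sigma\equiv\tfrac14(p\sigma-\sigma^2)+\big((1-\beta)\sigma_1\big)\sigma_1 .
$$
Finally, $\eta_P=\frac14(\eta+\delta)+z$, where $z=a\eta-\delta/4$ satisfies $|z|+|z_x|\le C\delta$. By \eqref{id1},
$$
zN=\partial_x(zq)-z_xq+\mez zu_b^2\equiv0 .
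$$
By \eqref{id2}, $\frac14(\eta+\delta)N\equiv\frac18\int_+(u^2-v^2)$. This proves \eqref{Ppart}.

\textbf{c)} We now add up. The integrals over the upper layer combine into
$$
\int_+\Big(\frac58(u^2-v^2)+\frac34(u^2+v^2)\Big)\ge\frac18\int_+|U|^2 .
$$
By \eqref{aniso}, the integrals over the lower region combine into $\int_-(\theta U_1)\cdot U_1$. Recall that $\eta_1=\partial_x^{-1}\sigma_1+o(\se)$. So the terms which are quadratic in $\eta_1$ or $\sigma_1$ are equivalent to $(A\sigma_1)\sigma_1$, where, by \eqref{theta},
$$
A=\frac32-\beta+\frac g{\xi^2}\Big(\frac12-\beta\Big)=\frac{g+\xi^2}{\xi^2}\,\theta .
$$
Using \eqref{elem}, we arrive at
\begin{equation}\label{equi}
S_{\rm high}+\partial_tB_{\rm high}\succeq\frac18\int_+|U|^2+\frac14\Lambda+(A\sigma_1)\sigma_1+\int_-(\theta U_1)\cdot U_1 .
\end{equation}

\textbf{d)} The symbols $A^{\pm1/2}$ are admissible. By Lemma~\ref{Lcalc}(ii), Young's inequality and \eqref{Gr},
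$$
c\,\sigma_1f_1\equiv c\,(A^{1/2}\sigma_1)(A^{-1/2}f_1)\succeq-\lambda(A\sigma_1)\sigma_1-\int_-(\gamma U_1)\cdot U_1,
$$
where
$$
\gamma=\frac{c_0^2}{4\lambda AG_0}=\frac{c_0^2\,\xi^2}{4\lambda\theta\,\omega_d^2}=\frac{c_0^2}{\lambda(\omega_d')^2}\,\theta\le\lambda\theta,
$$
by \eqref{theta} and \eqref{slow}. Since $\theta\ge1/4$, we have $\theta-\gamma\ge\alpha$ and $(1-\lambda)A\ge\alpha(1+g\xi^{-2})$. Lemma~\ref{Lcalc}(iii) therefore gives
$$
\int_-\big((\theta-\gamma)U_1\big)\cdot U_1\succeq\frac\alpha2\int_-|U_1|^2,\qquad
(1-\lambda)(A\sigma_1)\sigma_1\succeq\frac\alpha2(\sigma_1^2+g\eta_1^2).
$$
As $\alpha\le1/4$, the proposition follows from \eqref{equi}.
\end{proof}

\subsection{Low frequencies}
If $h<\infty$, we set $\nu=0$ and $B_{\rm low}=0$. If $h=\infty$, we set $\nu=1-g/4$ and
$$
P_y=\exp((y+\delta)|D|)\chi_0,\qquad Y=P_y\eta,\qquad \Psi=P_y\psi,\qquad B_{\rm low}=\nu\int_-Y\Psi_y .
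$$
In this case, integrating by parts in $y$ gives
\begin{align}
\partial_tB_{\rm low}&=\nu\,\eta_0\partial_t\psi_0+\nu\int_-(Y_t\Psi_y-Y_y\Psi_t),\label{Bt}\\
\partial_xB_{\rm low}&=\nu\,\eta_0\partial_x\psi_0-\nu I,\qquad I=\int_-(Y_y\Psi_x-Y_x\Psi_y).\label{Bx}
\end{align}

\begin{prop}\label{Plow}
There is a positive measure $\mu_\kappa$, independent of the solution, such that
$$
S_{\rm low}-c\,\eta_0\partial_x\psi_0+(\partial_t+c\partial_x)B_{\rm low}\succeq\alpha\,e_{\rm low}-\mu_\kappa*e .
$$
Its mass is at most $C\sqrt\kappa$, with $C$ independent of $\kappa$ and $\delta$.
\end{prop}

\begin{proof}
In this proof, $F=O_b(e)$ means that $|F|\le\mu*e$, where $\mu$ has mass at most $Cb$ and $C$ is independent of $\kappa$ and $\delta$. The kernels of $\chi_0$ and $\partial_x\chi_0$ have $L^1$ norms $O(1)$ and $O(\kappa)$. By the Cauchy--Riemann equations, it follows that
\begin{equation}\label{Ber}
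g\eta_0^2+\int_-|U_0|^2=O_1(e),\qquad \int_-|\partial_yU_0|^2=O_{\kappa^2}(e).
\end{equation}
We also have $\partial_x\psi_0=u_0|_{y=-\delta}+o(\se)$. When $g=1$, \eqref{WW2} and Lemma~\ref{Lsize} give
\begin{equation}\label{P0}
-\eta_0\partial_t\psi_0=\eta_0^2-\eta_0\partial_x\sigma_0+\eta_0\chi_0N\equiv\eta_0^2+\sigma_0^2 .
\end{equation}

\textbf{a)} \emph{Finite depth.} Here $g=1$. Since $v_0=0$ on the bottom, \eqref{Ber} shows that both $\int_-v_0^2$ and $(u_0|_{y=-\delta}-d^{-1}\int_-u_0)^2$ are $O_{\kappa^2}(e)$. Using \eqref{P0}, we get
$$
S_{\rm low}-c\,\eta_0\partial_x\psi_0\succeq e_{\rm low}-\frac{c_0}{\sqrt d}\,|\eta_0|\Big(\int_-u_0^2\Big)^{1/2}-O_\kappa(e).
$$
Letting $\xi\to0$ in \eqref{slow} gives $c_0\le\lambda\sqrt d$. So the middle term is at most $\lambda e_{\rm low}$ in absolute value, which proves the result.

\textbf{b)} \emph{Infinite depth.} The kernels of $P_y\partial_x$ and $P_y|D|$ have $L^1$ norms at most $Cn(y)$, where $n(y)=\min(\kappa,|y+\delta|^{-1})$ satisfies $\int_-n^2\le2\kappa$. Hence, for any function $k$,
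\begin{equation}\label{Pois}
\int_-|\nabla P_yk|^2\le\mu*k^2,\qquad\text{with $\mu$ of mass at most }C\kappa .
\end{equation}
Since $\psi=f+r$ and $\eta_t=|D|f-\partial_x\tilde r$, we deduce that
$$
\nabla\Psi=U_0+o(\se),\qquad Y_t=v_0+o(\se).
$$
Therefore $\int_-Y_t\Psi_y\equiv\int_-v_0^2$. Next, \eqref{WW2}, \eqref{id1} and $Y_{xx}=-Y_{yy}$ give
$$
\Psi_t=-gY-Y_{yy}+P_y\partial_x(\sigma-p-q).
$$
Here $|\sigma-p-q|\le2e$, and $|Y_y|\le C\delta n(y)$ because $|\eta|\le\delta$. So the last term contributes $o(e)$ to $\int_-Y_y\Psi_t$, and
$$
-\int_-Y_y\Psi_t\equiv\frac g2\eta_0^2+\frac12(|D|\eta_0)^2 .
$$
We insert these results in \eqref{Bt}. If $g=1$, the term $-(1-\nu)\eta_0\partial_t\psi_0$ remains, and we apply \eqref{P0} to it. In both cases we obtain
$$
S_{\rm low}+\partial_tB_{\rm low}\succeq\frac12\int_-u_0^2+\Big(\nu-\frac12\Big)\int_-v_0^2+\frac12\sigma_0^2+\frac g8\eta_0^2\ \ge\frac14e_{\rm low}.
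$$
This completes the proof if $g=0$, since then $c=0$.

If $g=1$, by \eqref{Bx} it remains to bound $c(1-\nu)\eta_0\partial_x\psi_0+c\nu I$. By \eqref{Ber},
$$
(u_0|_{y=-\delta})^2\le\kappa\int_-u_0^2+\kappa^{-1}\int_-(\partial_yu_0)^2=O_\kappa(e).
$$
By \eqref{Pois}, $\int_-|\nabla Y|^2=O_\kappa(e)$. Young's inequality now shows that $\eta_0\partial_x\psi_0$ and $I$ are both $O_{\sqrt\kappa}(e)+o(e)$.
\end{proof}

\section{The monotonicity formula}\label{s5}

We now prove Theorem~\ref{T4}. Set
$$
J(t,x)=\int_x^\infty m(t,x')\,dx'+B_{\rm low}+B_{\rm high}.
$$

\textbf{a)} \emph{Almost monotonicity.} By Lemma~\ref{Lid},
$$
(\partial_t+c\partial_x)J=S-cm+(\partial_t+c\partial_x)(B_{\rm low}+B_{\rm high}).
$$
Since $\partial_xB_{\rm high}\equiv0$, Propositions~\ref{Pmom}, \ref{Phigh} and \ref{Plow} imply that, for $|c|\le c_0$,
\begin{equation}\label{almost}
(\partial_t+c\partial_x)J\succeq\alpha e-\mu_\kappa*e .
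\end{equation}
We fix $\kappa$ so that $\mu_\kappa$ has mass at most $\alpha/6$. We then fix $\delta$ so that the term $o(e)$ in \eqref{almost} is controlled by a measure of mass at most $\alpha/6$.

Let $\rho\ge0$ be an even Schwartz function with $\rho(0)=2$ and with spectrum in $[-1,1]$. Set $\rho_R=\rho(\cdot/R)$. If $R>2/\kappa$, convolution with $\rho_R$ annihilates all functions with spectrum in $\{|\xi|\ge\kappa/2\}$. Moreover $\rho_R'=K_R*\rho_R$, where $\|K_R\|_{L^1}\le C/R$. Thus, if $|F|\le\mu'*e$, then
$$
|\rho_R*\partial_xF|\le|K_R|*\mu'*\rho_R*e .
$$
We fix $R$ so large that $\rho_R\ge1$ on $[-1,1]$, and that the term $\partial_xO(e)$ in \eqref{almost} contributes a measure of mass at most $\alpha/6$. We obtain
\begin{equation}\label{almost2}
(\partial_t+c\partial_x)(\rho_R*J)\ge\alpha\,\rho_R*e-\mu*\rho_R*e,
\end{equation}
where $\mu\ge0$ has mass at most $\alpha/2$ and depends neither on $c$ nor on the solution.

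\textbf{b)} \emph{Exact monotonicity.} The series
$$
M=\alpha^{-1}\sum_{j\ge0}(\mu/\alpha)^{*j}
$$
defines a finite positive measure, and $M*(\alpha k-\mu*k)=k$ for every bounded function $k$. Set $\J=M*\rho_R*J$. Convolving \eqref{almost2} with $M$ gives $(\partial_t+c\partial_x)\J\ge\rho_R*e$. Taking $c=\pm c_0$ proves \eqref{mono}.

\textbf{c)} \emph{Continuity.} By construction, $\J$ is bilinear in $(\eta,\psi)$ and commutes with translations. The first term of $\rho_R*J$ has the form $\int w\eta\psi_x\,dx$ with $w\in W^{1,\infty}$. It is therefore bounded by $C\|\eta\|_{H^{3/4}}\|\psi\|_{H^{1/4}}$. The other two terms are bounded by $C\|\eta\|_{L^2}\|\psi\|_{L^2}$. For $B_{\rm low}$, this follows from $|Y|\le C\L y^{-1/2}\|\eta\|_{L^2}$ and $|\Psi_y|\le C\L y^{-3/2}\|\psi\|_{L^2}$. Hence $\J$ is given by a continuous bilinear form on $H^{3/4}\times H^{1/4}$. In particular it is $C^1$ in $(t,x)$.

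\textbf{d)} \emph{Proof of \eqref{Jb}.} By \eqref{Bx},
$$
J=\int_x^\infty(m-\eta_0\partial_x\psi_0)+(1-\nu)\int_x^\infty\eta_0\partial_x\psi_0+\nu\int_x^\infty I+B_{\rm high},
$$
where the third term is absent if $h<\infty$. Any function which is $O(e)$ has $L^1$ norm at most $CE$.

By Proposition~\ref{Pmom}, $m-\eta_0\partial_x\psi_0=O(e)+\partial_xO(e)+F''$, where $F''\in L^1$ has its spectrum in $\{|\xi|\ge\kappa/2\}$. The primitive $\int_x^\infty F''$ is annihilated by $\rho_R$. So the first term contributes at most $CE$ to $\rho_R*J$. The same holds for $B_{\rm high}=O(e)$. It also holds for the second term, since $\nu\ne1$ implies $g=1$, and then $\eta_0\partial_x\psi_0=O(e)$. Finally,
$$
\|I\|_{L^1}\le\|\nabla Y\|_{L^2}\|\nabla\Psi\|_{L^2}\le C\|\eta_0\|_{\dot H^{1/2}}E^{1/2}.
$$
This proves \eqref{Jb} and completes the proof of Theorem~\ref{T4}.\qed

\section{The Kato smoothing effect}\label{s6}

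We shall use two elementary facts. By \eqref{elem}, for any interval $Q$,
\begin{equation}\label{osc}
\int_Q|\eta_x|\,dx\le\Big(2|Q|\int_Qe\Big)^{1/2}+\int_Qe .
\end{equation}
Next, let $\Theta\in C_0^\infty(\xR^2)$ be equal to $\vartheta(x)$ on the free surface at time $t$. Green's formula gives
\begin{equation}\label{Lip}
\Big|\frac d{dt}\int\vartheta\eta\,dx\Big|=\Big|\iint_{\Omega_t}\nabla\phi\cdot\nabla\Theta\,dx\,dy\Big|\le(2E)^{1/2}\|\nabla\Theta\|_{L^2}.
\end{equation}

\subsection{Proof of Theorem~\ref{T1}}
Suppose that $\int_x^{x+1}e\le\eps\le1$ for all $t$ and $x$, which is the case if $E\le\eps$. By \eqref{osc},
$$
|\eta(t,x)|\le\int_x^{x+1}(|\eta|+|\eta_x|)\le4\sqrt\eps .
$$
So \eqref{Hd} holds at all times if $\eps=\delta^2/64$. By \eqref{mono},
$$
\int_0^T\!\!\int_{|x-X(t)|\le1}e\,dx\,dt\le\J(T,X(T))-\J(0,X(0)).
$$
Since $\|\eta\|_{L^2}^2\le2E$, \eqref{Jb} gives $|\J|\le CE$. The other bound in \eqref{LED} is the continuity of $\mathcal B$.\qed

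\subsection{Proof of Theorem~\ref{T2}}
Fix $c_1\in(c_0,c_*)$, and apply Theorems~\ref{T1} and \ref{T4} with $c_1$ in place of $c_0$. Integrate \eqref{LED}, with $X(t)=ct$, over $|c|\le c_1$. If $t\ge1$ and $|x|\le c_0t$, the set of such $c$ with $|x-ct|\le1$ has measure at least $\min(1,c_1-c_0)/t$. This proves \eqref{cone1}.

The function $\J(t,0)$ is bounded and nondecreasing, so it has a limit $\J_\infty$. Moreover, $\J$ is nondecreasing along every line of speed at most $c_1$. Hence, for $|x|\le c_0t$,
$$
\J\big((1-c_0/c_1)t,0\big)\le\J(t,x)\le\J\big((1+c_0/c_1)t,0\big).
$$
Thus $\J(t,x)\to\J_\infty$ uniformly in the cone. By \eqref{mono}, the first term in \eqref{cone2} is at most $\J(t+1,x)-\J(t,x)$, so it tends to $0$ uniformly.

For the second term, let $t_n\to\infty$ and $|x_n|\le c_0t_n$. By \eqref{osc}, the functions $\eta(t_n,x_n+\cdot)$ are bounded in $W^{1,1}(-1,1)$, hence relatively compact in $L^2(-1,1)$. Given $\vartheta\in C_0^\infty(-1,1)$, consider the functions
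$$
t\longmapsto\int\vartheta(x)\,\eta(t_n+t,x_n+x)\,dx,\qquad 0\le t\le1 .
$$
They are uniformly Lipschitz by \eqref{Lip}. They tend to $0$ in $L^2(0,1)$ by the previous step. So they tend to $0$ at $t=0$, and therefore $\eta(t_n,x_n+\cdot)\to0$ in $L^2(-1,1)$.\qed

\subsection{Proof of Theorem~\ref{T3}}
We may assume $E>0$.

\textbf{a)} We first show that
\begin{equation}\label{amp}
\|\eta(t)\|_{L^\infty}\le\|\eta(0)\|_{L^\infty}+C(E+E^{1/2}t^{1/3}).
\end{equation}
Let $b\ge E$ and $x_1\in\xR$. By \eqref{osc}, the oscillation of $\eta$ on $[x_1-b,x_1+b]$ is at most $3(bE)^{1/2}\le3b$. Let $\vartheta\ge0$ be a standard bump function of integral $1$ and scale $b$, supported in this interval. At each time, take for $\Theta$ the product of $\vartheta(x)$ and a cutoff in $y$, of scale $b$, equal to $1$ for $|y-\eta(t,x_1)|\le3b$. Then $\|\nabla\Theta\|_{L^2}\le C/b$, and \eqref{Lip} gives
$$
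|\eta(t,x_1)|\le\|\eta(0)\|_{L^\infty}+3(bE)^{1/2}+CE^{1/2}t/b .
$$
The choice $b=\max(E,t^{2/3})$ proves \eqref{amp}.

\textbf{b)} The system is invariant under the scaling
$$
(\eta,\psi)\longmapsto\big(L^{-1}\eta(L^{3/2}t,Lx),\ L^{-1/2}\psi(L^{3/2}t,Lx)\big).
$$
This scaling divides $E$, $\|\eta\|_{L^\infty}$ and $\|\eta\|_{\dot H^{1/2}}$ by $L$, and preserves \eqref{cap}. By \eqref{amp} and the assumption on $L$, we may thus assume that $L=1$, that $E\le\delta^2$, and that \eqref{Hd} holds on $[0,T]$. If $T\le1$, the left side of \eqref{cap} is at most $ET\le ET^{1/3}$, and we are done.

Suppose that $T\ge1$, and let $k=T^{-2/3}$. By \eqref{id1},
$$
\|1_{|D|\le k}\,\eta_t\|_{\dot H^{1/2}}\le k\|f\|_{\dot H^{1/2}}+k^{3/2}\|\tilde r\|_{L^2}\le CkE^{1/2}.
$$
On the other hand, $\|\sigma\|_{L^2}^2\le2E$ and $\|p-\sigma\|_{L^1}\le E\le1$, so
$$
\|1_{k\le|D|\le2}\,\eta\|_{\dot H^{1/2}}\le k^{-1/2}\|1_{|D|\le2}\,p\|_{L^2}\le Ck^{-1/2}E^{1/2}.
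$$
Integrating the first bound in time and adding the second, we get, for $0\le t\le T$,
$$
\|1_{|D|\le2}\,\eta(t)\|_{\dot H^{1/2}}\le\|\eta(0)\|_{\dot H^{1/2}}+CE^{1/2}T^{1/3}.
$$
We obtain \eqref{cap} by integrating \eqref{mono} in time at $x=x_0$ and using \eqref{Jb}.

The last assertion of the theorem follows by taking $L=\max(L(T),C'T^{1/3})$, where $C'$ is a large constant depending on the data.\qed

\end{document}
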